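\documentclass{article}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[authoryear,round]{natbib}

\newcommand{\R}{{\mathbb R}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\nuc}{\check{\nu}}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\sloppy

\title{Admissibility of the best equivariant confidence set\\
for the parameter of a group model:\\
The role of volume growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In a statistical model generated by a connected Lie group, we show that the
best equivariant confidence set for the parameter is admissible in the sense
of \cite{Jos69} if and only if the group has at most quadratic volume growth,
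subject to mild smoothness and moment conditions. This determines which
groups produce the Stein phenomenon for set-estimation, and it gives a
counterpart of the Hunt--Stein theorem for admissibility. The number of
parameters does not decide the matter. For example, every non-trivial
equivariant confidence region for the mean and the variance of a univariate
normal population is inadmissible. As a technical contribution, we introduce
a way of improving a confidence set that moves coverage probability along
random paths in the parameter space.
\end{abstract}

\section{Introduction and overview}
\label{S1}

Many of the exact confidence sets in common use are singled out by
invariance: A group acts on the model, and one takes the best set among those
that respect this action. One would like to know what is lost by this
restriction. For minimaxity, the Hunt--Stein theorem gives an answer that
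depends on the group only. Nothing is lost if the group is amenable; see
\cite{Kie57}, \cite{Bon81} and, for confidence sets, \cite{Hoo82}. For
admissibility, amenability is not enough, as the Stein phenomenon in $\R^3$
shows, and to our knowledge it has remained open which property of the group
should take its place. In this paper we answer that question for confidence
sets for the full parameter. Let $V(k)$ be the Haar measure of the $k$-th
power of a compact neighborhood of the identity. If $V(k)=O(k^2)$, then no
other procedure is as good as the best equivariant set in both volume and
coverage probability. In all other cases, there is a non-randomized
confidence set that has exactly the same coverage probability and that is
strictly smaller for every value of the data; see Theorem~\ref{t1}.

Apart from compact groups, where Haar measure is a proper prior, the answer
was known mainly for groups of translations. The usual confidence ball for a
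$p$-variate normal mean is admissible if $p\leq 2$ \citep{Jos69} and
inadmissible if $p\geq 3$ \citep{Bro66,Jos67}. Explicit improvements were
found by \cite{Hwa82} and are surveyed by \cite{Cas12}. Other location
families are treated by \cite{Bro66}, \cite{Jos70} and \cite{Bro74}. For the
location-scale group, there are results on one parameter at a time, and these
point in opposite directions. The usual procedures for the scale are
inadmissible \citep{Ste64,Bro68,Coh72}, whereas \cite{Lee17} prove that the
usual confidence set for one or two normal means is admissible when the
variance is unknown.

A general answer is suggested by the link between admissibility and
recurrence. \cite{Bro71} established this link for point estimators of a
normal mean, and \cite{Bro79} extended it heuristically to other problems.
\cite{Eat92} showed, for general models and for losses of quadratic type,
that recurrence of a certain Markov chain is sufficient for (almost)
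admissibility, and \cite{Kom06} obtained asymptotic improvements of
predictive densities from superharmonic functions on the parameter space. The
connected Lie groups that carry a recurrent random walk are those of at most
quadratic growth \citep{Bal81}. Our theorem is therefore a finite-sample
equivalence between admissibility and recurrence, for set-estimation and for
all such groups, whether or not they are commutative, unimodular or amenable.

Our findings also bear on the rule of thumb that the Stein phenomenon sets in
at dimension three. The location-scale group has dimension two but grows
exponentially. As a result, the classical joint regions for the mean and the
variance of a normal population, reviewed by \cite{Arn98}, are inadmissible,
and so are the equivariant regions for the two parameters of a logistic or a
Weibull population; see Theorem~\ref{t2}. The group of rigid motions of the
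plane has dimension three but grows quadratically, and there the best
equivariant set is admissible. We also find where the critical exponent $2$
comes from. It equals $1+\gamma$, where $t^\gamma$ is the order of the
probability that the log-density is within $t$ of its value on the boundary
of the set; see Proposition~\ref{core}.

For admissibility, we use the key idea of \cite{Lee17}, which builds on
\cite{Bly51} and \cite{Jos69}. Volume is given a weight that depends on the
data, and the invariant prior is approximated by un-normed proper priors. In
the critical case the resulting risk difference is only bounded. But
boundedness shows that a certain integral is finite, and the smallness of the
tails of that integral then forces it to be zero. We obtain inadmissibility
by reversing the exchanges between volume and coverage that this argument
rules out. The construction needs neither shrinkage estimators nor estimates
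of Green functions.

The rest of the paper is arranged as follows. Section~\ref{S2} contains
Theorems~\ref{t1} and~\ref{t2}, both of which follow from
Proposition~\ref{core}. The two parts of that proposition are proved in
Sections~\ref{S3} and~\ref{S4}. The second proof relies on a family of random
paths, which we construct in Section~\ref{S5}. Some technical arguments are
deferred to Appendices~\ref{AA}--\ref{AC}.

\section{Main results}
\label{S2}

\subsection{The group model}
\label{S2.1}

Throughout, $G$ is a connected Lie group, $\lambda$ is a left Haar measure,
and $\rho(B)=\lambda(B^{-1})$ is the corresponding right Haar measure. Fix a
compact symmetric neighborhood $U$ of the identity, and set
$$
|g| \quad=\quad \min\{k\geq 1:\; g\in U^k\}
\qquad\text{and}\qquad
V(k)\quad=\quad\lambda(U^k)\quad=\quad\rho(U^k).
$$
By a theorem of \cite{Gui73} and \cite{Jen73}, either $V(k)/k^d$ is bounded
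away from zero and infinity for some integer $d\geq 0$, or $V(k)$ grows
exponentially. We set $d(G)=d$ in the first case and $d(G)=\infty$ in the
second. This number does not depend on $U$.

The unknown parameter is $\theta\in G$. The data are $(x,a)$, where
$x=\theta e$, and where the law of $(e,a)$ does not depend on $\theta$. The
ancillary statistic $a$ has distribution $m$ on a standard Borel space $\A$,
which may be a single point. Expectations with respect to $(e,a)$ are denoted
by $E$. Subsets of $G$ are measured by
$\nu(d\theta)=\chi(\theta)\lambda(d\theta)$, where $\chi$ is a continuous
homomorphism from $G$ into the multiplicative group $(0,\infty)$. [One may
think of $\chi=1$. Other choices give, for instance, ordinary area in the
location-scale model.] Set $\nuc(B)=\nu(B^{-1})$. We assume that $e$ has a
jointly measurable conditional density $f(e|a)$ with respect to $\nuc$.

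As in \cite{Jos69}, a (possibly randomized) confidence procedure is a
measurable function $\phi(x,a,\theta)$ with values in $[0,1]$, namely the
probability that $\theta$ is included given the data. Its volume and its
coverage probability are
\begin{align}
\label{vol}
\upsilon_\phi(x,a) &\quad=\quad \int\phi(x,a,\theta)\,\nu(d\theta)
\quad=\quad \chi(x)\int\phi(x,a,xe^{-1})\,\nuc(de),\\
\label{cov}
\pi_\phi(\theta) &\quad=\quad
\iint\phi(\theta e,a,\theta)\,f(e|a)\,\nuc(de)\,m(da).
\end{align}
We write $\upsilon_i$ and $\pi_i$ for the volume and the coverage probability
of a procedure $\phi_i$. A procedure $\phi_0$ is admissible if every $\phi_1$
with $\upsilon_1\leq\upsilon_0$ almost everywhere and with
$\pi_1(\theta)\geq\pi_0(\theta)$ for each $\theta$ coincides with $\phi_0$
almost everywhere.

A procedure is equivariant if it is a function of $\theta^{-1}x$ and $a$. By
the Neyman--Pearson lemma, the best equivariant procedures are of the form
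$$
\phi_0(x,a,\theta)\quad=\quad 1\{f(\theta^{-1}x|a)>\kappa(a)\}
$$
(up to ties), for some measurable $\kappa:\A\to(0,\infty)$. We fix such a
$\kappa$ and call $\phi_0$ the standard procedure. A constant $\kappa$ gives
the equivariant set of smallest expected volume at its level, and another
choice gives the smallest set of prescribed conditional level. Note that
$\pi_0$ is constant and that $\upsilon_0(x,a)\leq\chi(x)/\kappa(a)$. Set
$$
r\quad=\quad r(e,a)\quad=\quad\log\frac{f(e|a)}{\kappa(a)}
\qquad\text{and}\qquad
M(t)\quad=\quad E\Big[\,|e|\;1\{|r|\leq t|e|\}\Big].
$$
We call $\phi_0$ regular if, for each $a$, the density $f(\cdot|a)$ is
continuous and vanishes at infinity, the set $S_a=\{e: r(e,a)=0\}$ is
non-empty, and $r(\cdot,a)$ is continuously differentiable near $S_a$ with no
critical point on $S_a$.

\begin{theorem}\label{t1}
Let $G$ be a connected Lie group. Assume that the standard procedure $\phi_0$
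is regular, that $E|e|<\infty$, and that $M(t)=O(t)$ as $t\downarrow 0$. Then
$\phi_0$ is admissible if and only if $d(G)\leq 2$. If $d(G)\geq 3$, there is
a non-randomized procedure $\phi_1$ with
\begin{equation}\label{dom}
\pi_1(\theta)=\pi_0(\theta)\;\text{ for each }\theta
\qquad\text{and}\qquad
\upsilon_1(x,a)<\upsilon_0(x,a)\;\text{ for each }(x,a).
\end{equation}
\end{theorem}

\begin{remark}\normalfont
The conditions on $E|e|$ and $M(t)$ are needed only for admissibility. If
there is no ancillary statistic, both follow from regularity and from
$E|e|^2<\infty$; see Remark~\ref{RA}. If $f$ is smooth, then almost every
level is free of critical points, by Sard's theorem.
\end{remark}

Theorem~\ref{t1} is the case $\gamma=1$ of the following result, in which the
density may cross the level $\kappa(a)$ at any power rate. For $\gamma>0$,
set
$$
\psi_a(e)\quad=\quad\sgn(r(e,a))\;|r(e,a)|^\gamma .
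$$
We call $\phi_0$ regular of order $\gamma$ if the definition of regularity is
met with $\psi_a$ in place of $r(\cdot,a)$.

\begin{proposition}\label{core}
Let $G$ be a connected Lie group, and fix $\gamma>0$.
\begin{enumerate}
\item[(i)] If $E|e|<\infty$, if $M(t)=O(t^\gamma)$ as $t\downarrow0$, and if
$d(G)\leq 1+\gamma$, then $\phi_0$ is admissible.
\item[(ii)] If $\phi_0$ is regular of order $\gamma$ and if $d(G)>1+\gamma$,
then there is a non-randomized procedure $\phi_1$ that satisfies \eqref{dom}.
\end{enumerate}
\end{proposition}

\begin{remark}\normalfont
Suppose that there is no ancillary statistic, that $\phi_0$ is regular of
order $\gamma$, and that $E|e|^{1+\gamma}<\infty$. By
Proposition~\ref{core} and Remark~\ref{RA}, $\phi_0$ is then admissible if
and only if $d(G)\leq1+\gamma$. For example, take $G=\R^p$ and a continuous
radial density that is strictly decreasing, has all moments, and satisfies
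$r=\sgn(1-\|e\|)\,|1-\|e\||^{1/\gamma}$ near the unit sphere. The unit ball
centered at $x$ is inadmissible in the plane if $\gamma=1/3$, and it is
admissible in $\R^3$ if $\gamma=2$.
\end{remark}

\subsection{The location-scale model}
\label{S2.2}

Let $z_1,\dots,z_n$, $n\geq2$, be independent with density
$\sigma^{-1}f_0((z-\mu)/\sigma)$, where $f_0$ is known and where
$\theta=(\mu,\sigma)\in\R\times(0,\infty)$ is unknown. The group operation is
$(\mu,\sigma)(u,v)=(\mu+\sigma u,\sigma v)$, so that
$\lambda=\sigma^{-2}d\mu\,d\sigma$ and $\rho=\sigma^{-1}d\mu\,d\sigma$. Write
$\bar z$ for the sample mean and $w$ for the square root of
$\sum_i(z_i-\bar z)^2$. The sample is equivalent to $x=(\bar z,w)$ together
with the configuration $a$ given by $a_i=(z_i-\bar z)/w$. We measure regions
by $\nu=\sigma^k\lambda$ for some $k\geq0$. The values $k=2$ and $k=3$
correspond to area in the $(\mu,\sigma)$-plane and in the
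$(\mu,\sigma^2)$-plane, respectively.

\begin{theorem}\label{t2}
Assume that $f_0$ is positive, log-concave and continuously differentiable.
Let $\phi$ be any equivariant confidence procedure for $(\mu,\sigma)$ whose
conditional coverage probability given $a$ lies strictly between $0$ and $1$
for each $a$. Then there is a non-randomized confidence region that has the
same coverage probability as $\phi$ for each $(\mu,\sigma)$, and that has
strictly smaller volume for each $(x,a)$.
\end{theorem}

\begin{proof}
We have $\rho(\theta B)=\sigma\rho(B)$. If $\theta\in U$ has $\sigma>1$, then
$V(j+1)\geq\rho(\theta^jU)=\sigma^j\rho(U)$, whence $d(G)=\infty$.

Given $a$, the Lebesgue density of $e=(u,v)$ is proportional to
$v^{n-2}\prod_if_0(u+va_i)$. Since $\nuc=v^{-k-1}du\,dv$, we get
$$
f(u,v|a)\quad\propto\quad v^{n-1+k}\prod_{i=1}^nf_0(u+va_i).
$$
A log-concave density is bounded and decays exponentially, and
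$\sum_i(u+va_i)^2=nu^2+v^2$. Hence $f(\cdot|a)$ vanishes at infinity in $G$.
Its logarithm is concave and continuously differentiable in $(u,v)$, so that
each critical point is a maximizer. Because $\log v$ is strictly concave, all
maximizers have the same $v$. In particular, each level set is a null set.
There is thus a unique (and measurable) $\kappa(a)$, strictly between $0$ and
$\max f(\cdot|a)$, for which $\phi_0$ and $\phi$ have the same conditional
coverage probability. This $\phi_0$ is regular, and
$\upsilon_0\leq\upsilon_\phi$ by the Neyman--Pearson lemma. Now apply
Proposition~\ref{core}(ii) with $\gamma=1$.
\end{proof}

\begin{remark}\normalfont
(i) Theorem~\ref{t2} covers normal, logistic and extreme-value samples, and
hence also Weibull samples after taking logarithms. For normal samples it
applies, at each level in $(0,1)$, to the equivariant region of minimal area,
to the exact likelihood ratio region, and to Mood's region.

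(ii) Let $G$ be the group of lower triangular $p\times p$ matrices with
positive diagonal, and let $x$ be the Cholesky factor of a Wishart matrix
with $n\geq p$ degrees of freedom and scale matrix $\theta\theta'$. For
$\chi=1$ we have
$f(e)\propto\prod_ie_{ii}^{\,n+p+1-2i}\exp(-\mathrm{tr}(ee')/2)$, so that
$\phi_0$ is regular at each level in $(0,1)$. For $p\geq2$ the group is not
unimodular, and so $d(G)=\infty$ as in the preceding proof. The standard
confidence set for a covariance matrix is therefore inadmissible.

(iii) The group of rigid motions $(u,Q)$ of $\R^p$ has $d(G)=p$. Take
$f(u,Q)\propto\exp(-\|u\|^2/2+c\,\mathrm{tr}\,Q)$ with $c>0$, and let
$\kappa\in(0,\max f)$ avoid the finitely many critical values of $f$. The
standard set for position and orientation is admissible in the plane, where
there are three parameters, and it is inadmissible in space.
\end{remark}

\begin{remark}\normalfont
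Our results concern confidence sets for all of $\theta$. They do not cover
point estimators, or confidence sets in the presence of nuisance parameters.
The latter can behave differently: Student's interval for $\mu$ is admissible
by the theorem of \cite{Lee17}, although $d(G)=\infty$. Also, the procedure
in \eqref{dom} serves to prove inadmissibility. We do not claim that it has a
convenient shape or that the gain is large.
\end{remark}

\section{Proof of Proposition~\ref{core}(i)}
\label{S3}

We first fix some notation that is also used in Section~\ref{S4}. On the
space of triples $(\theta,e,a)$, consider the measure
$\Lambda=\rho\otimes\nuc\otimes m$. For a procedure $\phi_1$, set
$$
\delta(\theta,e,a)\quad=\quad
\phi_1(\theta e,a,\theta)-\phi_0(\theta e,a,\theta).
$$
Then
\begin{equation}\label{sign}
-1\leq\delta\leq0\;\text{ if }r>0,
\qquad\text{and}\qquad
0\leq\delta\leq1\;\text{ if }r\leq0.
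\end{equation}
Conversely, each measurable $\delta$ that satisfies \eqref{sign} defines a
procedure. Because $\rho$ is right-invariant, \eqref{vol} and \eqref{cov}
give
\begin{align}
\label{F1}
\int h(\theta)\,f\,\delta\;d\Lambda
&\quad=\quad\int h(\theta)\,(\pi_1(\theta)-\pi_0)\,\rho(d\theta),\\
\label{F2}
\int H(\theta e,a)\,\delta\;d\Lambda
&\quad=\quad\iint H(x,a)\,
\frac{\upsilon_1(x,a)-\upsilon_0(x,a)}{\chi(x)}\,\rho(dx)\,m(da)
\end{align}
whenever the integrals on the left converge absolutely.

Now assume that $\upsilon_1\leq\upsilon_0$ almost everywhere and that
$\pi_1\geq\pi_0$. For $R\geq1$, we use the un-normed prior
$h_R(\theta)\rho(d\theta)$ with $h_R(\theta)=\exp(-|\theta|/R)$, and we give
volume the data-dependent weight $H(x,a)=\kappa(a)h_R(x)$. Summation by parts
shows that
$$
I_R\quad=\quad\int h_R\,d\rho
\quad\leq\quad\frac1R\sum_{k\geq1}\exp(-k/R)\,V(k)
\quad=\quad O(R^{1+\gamma}).
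$$
With these choices, the integrals in \eqref{F1} and \eqref{F2} converge
absolutely, because $\kappa(\upsilon_1+\upsilon_0)/\chi\leq2$. We obtain
\begin{equation}\label{key}
0\quad\leq\quad
\int\delta\,\Big(h_R(\theta)f-h_R(\theta e)\kappa\Big)\,d\Lambda .
\end{equation}

Write $w_R=w_R(\theta,e)$ for the larger one of $h_R(\theta)$ and
$h_R(\theta e)$. Since $|\theta e|$ and $|\theta|$ differ by at most $|e|$,
the smaller one is at least $w_R\exp(-|e|/R)$. Also,
$\int w_R\,\rho(d\theta)\leq2I_R$ for each $e$. On $\{f=0\}$, the integrand
in \eqref{key} is non-positive. On $\{f>0\}$, by \eqref{sign}, it equals
$|\delta|\min(f,\kappa)$ multiplied by
$h_R(\theta e)-h_R(\theta)\exp(|r|)$ if $r>0$, and by
$h_R(\theta)-h_R(\theta e)\exp(|r|)$ if $r\leq0$. In both cases, this factor
is at most
$$
w_R\Big(1-\exp(|r|-|e|/R)\Big)\quad\leq\quad w_R\Big(|e|/R-|r|\Big).
$$
Let $Q$ be the measure with density $\min(f,\kappa)$ with respect to
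$\nuc\otimes m$, and note that $Q$ is bounded by the law of $(e,a)$. It
follows that
\begin{equation}\label{AR}
A_R\quad:=\quad\iint|\delta|\,w_R\,|r|\;d\rho\,dQ
\quad\leq\quad\frac1R\iint|\delta|\,w_R\,|e|\;d\rho\,dQ\quad<\quad\infty .
\end{equation}

To bound the right-hand side, observe that
$|e|\leq|e|\,1\{|r|\leq t|e|\}+|r|/t$ for each $t>0$. As $M$ is bounded, we
have $M(t)\leq Kt^\gamma$ for some constant $K$ and for all $t>0$. Taking
$t=\epsilon/R$, we get for each measurable $F\subseteq G$ and each
$\epsilon>0$ that
\begin{equation}\label{split}
\begin{split}
\frac1R\int\!\!\int_F|\delta|\,w_R\,|e|\;d\rho\,dQ
&\quad\leq\quad\frac{2I_R}{R}\,M(\epsilon/R)
+\frac1\epsilon\int\!\!\int_F|\delta|\,w_R\,|r|\;d\rho\,dQ\\
&\quad\leq\quad C\epsilon^\gamma
+\frac1\epsilon\int\!\!\int_F|\delta|\,w_R\,|r|\;d\rho\,dQ,
\end{split}
\end{equation}
where $C$ does not depend on $R$, $\epsilon$ or $F$.

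We use \eqref{split} twice. First take $F=G$ and $\epsilon=2$. Then
\eqref{AR} gives $A_R\leq2^{1+\gamma}C$. Since $w_R\uparrow1$ as
$R\to\infty$, we see that
$$
A\quad:=\quad\iint|\delta|\,|r|\;d\rho\,dQ
\quad=\quad\lim_{R\to\infty}A_R\quad<\quad\infty .
$$
Next, split the right-hand side of \eqref{AR} according to whether $\theta$
lies in $U^k$, and use \eqref{split} on the complement of $U^k$. This gives
$$
A_R\quad\leq\quad\frac{V(k)\,E|e|}{R}\;+\;C\epsilon^\gamma\;+\;
\frac1\epsilon\int\!\!\int_{G\setminus U^k}|\delta|\,|r|\;d\rho\,dQ .
$$
Let $R\to\infty$, then $k\to\infty$, and then $\epsilon\to0$. Because $A$ is
finite, we find that $A=0$.

Hence $\delta=0$ almost everywhere on $\{f>0,\,r\neq0\}$. The set $\{r=0\}$
is a null set, because its probability is at most $M(t)$ for each $t>0$. On
the remaining set $\{f=0\}$ we have $\delta\geq0$, and
$\upsilon_1\leq\upsilon_0$ forces $\delta=0$ almost everywhere there as well.
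This completes the proof. \qed

\section{Proof of Proposition~\ref{core}(ii)}
\label{S4}

Consider two parameter values $\theta$ and $\theta'$, where $\theta$ lies
just outside and $\theta'$ lies just inside the standard set for the data
$(x,a)$. That is, $x=\theta b=\theta'b'$, where $\psi_a(b)$ is slightly
negative and $\psi_a(b')$ is slightly positive. If we put $\theta$ into the
set and take $\theta'$ out, the volume stays the same, coverage is gained at
$\theta$, and slightly more coverage is lost at $\theta'=\theta bb'^{-1}$. We
call the triple $(a,b,b')$ an exchange. The loss at $\theta'$ can be made up
by a second exchange, and so on. We will string infinitely many exchanges
together along a random path, so that the deficit is never incurred.

The next lemma says that any small step in $G$ can be made by two exchanges,
uniformly in their distance from the boundary. It is proved in
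Appendix~\ref{AB}. The neighborhood $U$ in the lemma may be smaller than the
one in Section~\ref{S2}, which is harmless because $d(G)$ does not depend on
$U$. Inequalities between measures are understood setwise.

\begin{lemma}\label{exchange}
Under the assumptions of Proposition~\ref{core}(ii), there are a relatively
compact Borel set $O\subseteq G$, a compact symmetric neighborhood $U$ of the
identity, positive constants $K$ and $s_0$, and measures $\mu_s$,
$0<s\leq s_0$, on $\A\times G\times G$, with the following properties.
\begin{enumerate}
\item[(a)] For $\mu_s$-almost all $(a,b,b')$, we have $b,b'\in O$,
$\kappa(a)\geq1/K$, and $-s<\psi_a(b)<0<\psi_a(b')<s$.
\item[(b)] The total mass of $\mu_s$ is at most $K$. Its $(b,a)$-marginal and
its $(b',a)$-marginal are both at most $(K/s)\,\nuc\otimes m$.
\item[(c)] The image of $\mu_s\otimes\mu_s$ under the map that sends two
exchanges to $b_1b_1'^{-1}b_2b_2'^{-1}$ is at least $K^{-1}\lambda|_{U^3}$.
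\end{enumerate}
\end{lemma}

Fix a finite number $D$ with $1+\gamma<D\leq d(G)$. In what follows, $C$
denotes finite constants that do not depend on the indices $i$ and $j$.
Proposition~\ref{path} in Section~\ref{S5} provides a random sequence
$y_0,y_1,\dots$ in $G$ such that $y_0$ is $\lambda$-uniform on $U$, and such
that the law of $(y_j,\,y_j^{-1}y_{j+1})$ is at most
$p_j\,\rho\otimes\lambda|_{U^3}$ with $p_j=C(1+j)^{-D}$. Set
$s_j=s_0(1+j)^{-D\gamma/(1+\gamma)}$. Both $p_j/s_j$ and $s_j^{1/\gamma}$ are
constant multiples of $(1+j)^{-D/(1+\gamma)}$, so that
\begin{equation}\label{sums}
\sum_{j\geq0}\frac{p_j}{s_j}\;<\;\infty
\qquad\text{and}\qquad
\sum_{j\geq0}s_j^{1/\gamma}\;<\;\infty .
\end{equation}

Given the path, and independently for each $j\geq0$, draw two exchanges
$(a_i,b_i,b_i')$, $i=2j+1,\,2j+2$, from a regular conditional distribution of
$\mu_{s_j}\otimes\mu_{s_j}$ given that the product in
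Lemma~\ref{exchange}(c) equals $y_j^{-1}y_{j+1}$. By
Lemma~\ref{exchange}(c), this is almost surely well-defined, and the joint
law of $y_j$ and these two exchanges is at most
\begin{equation}\label{joint}
Kp_j\;\rho\otimes\mu_{s_j}\otimes\mu_{s_j}.
\end{equation}
Set $\theta_0=y_0$, and for $i\geq1$ set
$$
x_i\quad=\quad\theta_{i-1}b_i
\qquad\text{and}\qquad
\theta_i\quad=\quad x_ib_i'^{-1}.
$$
Then $\theta_{2j}=y_j$. For $i\in\{2j+1,2j+2\}$, each of $\theta_{i-1}$ and
$\theta_i$ is obtained from $y_j$ by multiplying on the right with a function
of the two exchanges. Such a multiplication leaves the measure \eqref{joint}
unchanged, because $\rho$ is right-invariant. With Lemma~\ref{exchange}(b),
we conclude that
\begin{equation}\label{dens}
\text{the laws of }(\theta_{i-1},b_i,a_i)\text{ and of }(\theta_i,b_i',a_i)
\text{ are at most }\;C\,\frac{p_j}{s_j}\,\Lambda .
\end{equation}

We now choose the size $W_i$ of the $i$-th exchange so that its gain in
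coverage, $c_i$, equals the loss caused by the preceding exchange. Set
$c_1=1$ and
$$
W_i\quad=\quad\frac{c_i}{f(b_i|a_i)},
\qquad\qquad
c_{i+1}\quad=\quad W_i\,f(b_i'|a_i).
$$
For $i\in\{2j+1,2j+2\}$, Lemma~\ref{exchange}(a) gives
$c_{i+1}/c_i\leq\exp(2s_j^{1/\gamma})$ and
$f(b_i|a_i)\geq K^{-1}\exp(-s_0^{1/\gamma})$. By the second relation in
\eqref{sums}, we thus have $W_i\leq C$ for all $i$, almost surely. Let
$\alpha_i$ and $\beta_i$ be the densities, with respect to $\Lambda$, of the
measures
$$
B\mapsto E\big[W_i\,1\{(\theta_{i-1},b_i,a_i)\in B\}\big]
\qquad\text{and}\qquad
B\mapsto E\big[W_i\,1\{(\theta_i,b_i',a_i)\in B\}\big],
$$
where $E$ now refers to the random path and its exchanges. By \eqref{dens}
and the first relation in \eqref{sums}, we can choose versions such that
$\alpha=\sum_i\alpha_i$ and $\beta=\sum_i\beta_i$ are bounded by a positive
constant $C_0$. We may also assume that $\alpha$ vanishes outside
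$\{e\in O,\,r<0\}$ and that $\beta$ vanishes outside $\{e\in O,\,r>0\}$.
Therefore $\delta=(\alpha-\beta)/C_0$ satisfies \eqref{sign}.

Consider the effect of $\delta$ on the volume. Since
$\theta_{i-1}b_i=x_i=\theta_ib_i'$, the measures $\alpha_i\Lambda$ and
$\beta_i\Lambda$ have the same image under the map
$(\theta,e,a)\mapsto(\theta e,a)$. As in \eqref{F2}, this means that
$$
\int\alpha_i(xe^{-1},e,a)\,\nuc(de)\quad=\quad
\int\beta_i(xe^{-1},e,a)\,\nuc(de)
$$
for almost all $(x,a)$. The sum over $i$ of either side is at most
$C_0\nuc(O)$. So $\delta$ leaves the volume unchanged almost everywhere.

For the effect on the coverage probability, let $n_i$ be the $\rho$-density
of the measure $B\mapsto E[c_i\,1\{\theta_{i-1}\in B\}]$. By our choice of
$W_i$, we have
$$
\iint\alpha_i\,f\;d\nuc\,dm\quad=\quad n_i(\theta)
\qquad\text{and}\qquad
\iint\beta_i\,f\;d\nuc\,dm\quad=\quad n_{i+1}(\theta)
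$$
for almost all $\theta$. Because $\sum_in_i\leq C_0$, the differences
telescope, and $\delta$ changes the coverage probability by $n_1/C_0$ almost
everywhere. Now $n_1$ is the density of $y_0$, which is positive on $U$.

Choose $g_1,g_2,\dots$ so that the sets $g_lU$ cover $G$, and let $\phi_2$ be
the procedure that corresponds to
$\sum_{l\geq1}2^{-l}\delta(g_l^{-1}\theta,e,a)$. This function again
satisfies \eqref{sign}. By the preceding two paragraphs, we have
$\upsilon_2=\upsilon_0$ and $\pi_2>\pi_0$ almost everywhere. Regularity
entails that $\pi_0>0$ and that $\upsilon_0>0$. Hence
$$
\phi_3(x,a,\theta)\quad=\quad
\phi_2(x,a,\theta)\;\frac{\pi_0}{\max\{\pi_0,\pi_2(\theta)\}}
$$
satisfies $\pi_3=\pi_0$ and $\upsilon_3<\upsilon_0$ almost everywhere.
Moreover, $\phi_3$ vanishes unless $\theta^{-1}x\in O$ or
$\phi_0(x,a,\theta)=1$. The following lemma, which is proved in
Appendix~\ref{AC}, therefore applies to $\phi_3$.

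\begin{lemma}\label{pure}
Assume that $G$ has positive dimension. Let $\phi$ be a procedure that
vanishes outside a measurable set $T$, where
$\nu\{\theta:(x,a,\theta)\in T\}<\infty$ for each $(x,a)$. Then there is a
non-randomized procedure whose volume and coverage probability agree with
those of $\phi$ almost everywhere.
\end{lemma}

We obtain a non-randomized $\phi_1$ that satisfies \eqref{dom} except on a
null set of $\theta$'s and on a null set of data points. On the first null
set, replace $\phi_1$ by $\phi_0$; this changes no volume. Then, on the
second null set, replace $\phi_1$ by $0$; this changes no coverage
probability. The resulting procedure satisfies \eqref{dom}. \qed

\begin{remark}\normalfont
The two sums in \eqref{sums} explain the critical exponent. A boundary layer
of width $s$ has room for exchanges of total size proportional to $s$, and
each exchange in it loses a fraction of order $s^{1/\gamma}$. For a path with
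density $p_j$ at time $j$, both requirements can be met if
$\sum_jp_j^{1/(1+\gamma)}<\infty$. The symmetric random walk on $G$ spreads
too slowly to give the sharp condition in this way, which is why we use the
paths of the next section.
\end{remark}

\section{On random paths with small densities}
\label{S5}

We construct paths that take bounded steps and that have, at time $j$, a
density as small as the volume growth permits. Flows built from random paths
are a familiar way of proving transience; cf.\ \cite{Lyo83} and \cite{Ben98}.
The averaging over balls used below is a pathwise form of an argument of
\cite{Cou93}.

\begin{proposition}\label{path}
Let $G$ be a connected Lie group, let $U$ be a compact symmetric neighborhood
of the identity, and let $D$ be a finite number with $0\leq D\leq d(G)$. Then
there are a constant $C$ and a random sequence $y_0,y_1,\dots$ in $G$ such
that $y_0$ is $\lambda$-uniform on $U$, and such that the law of
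$(y_j,\,y_j^{-1}y_{j+1})$ is at most
$C(1+j)^{-D}\,\rho\otimes\lambda|_{U^3}$ for each $j\geq0$.
\end{proposition}

\begin{proof}
Let $\zeta_0,\zeta_1,\dots$ be independent and $\lambda$-uniform on $U$. We
set $y_j=w_j\zeta_j$, where the sequence $(w_j)$ is independent of
$(\zeta_j)$, starts at the identity, and satisfies $w_j^{-1}w_{j+1}\in U$.
Given $(w_j)$ and $\zeta_j$, the increment
$y_j^{-1}y_{j+1}=\zeta_j^{-1}w_j^{-1}w_{j+1}\zeta_{j+1}$ is $\lambda$-uniform
on a left translate of $U$ that is contained in $U^3$. So it suffices to
choose $(w_j)$ such that the $\rho$-density of $y_j$ is at most
$C(1+j)^{-D}$.

Suppose first that $G$ is not unimodular. Then $\rho(gB)=\Delta(g)\rho(B)$
for a non-trivial homomorphism $\Delta:G\to(0,\infty)$. Because $U$ is
symmetric and generates $G$, there is a $g\in U$ with $\Delta(g)>1$. Take
$w_j=g^j$. The $\rho$-density of $\zeta_j$ is bounded by some constant $C'$,
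and hence
$$
P(y_j\in B)\quad\leq\quad C'\rho(g^{-j}B)
\quad=\quad C'\Delta(g)^{-j}\rho(B).
$$
This is more than we need.

Suppose now that $G$ is unimodular, so that $\lambda=\rho$. Let
$\xi_0,\xi_1,\dots$ be independent, with $\xi_k$ uniform on $U^{2^k}$. Write
$\xi_k$ as a word of $2^k$ letters from $U$. [This can be done measurably,
because a continuous surjection between compact metric spaces has a Borel
section.] Concatenate these words, and let $w_j$ be the product of the first
$j$ letters. For $j\geq1$, choose $k\geq0$ so that
$2^{k+1}-1\leq j<2^{k+2}-1$. Then $y_j=u\,\xi_k\,v$, where
$u=\xi_0\cdots\xi_{k-1}$, and where $v$ is a function of $\xi_{k+1}$ and
$\zeta_j$. Since $(u,v)$ is independent of $\xi_k$ and since $\rho$ is
invariant on both sides, the density of $y_j$ is at most $1/V(2^k)$. This is
at most $C(1+j)^{-D}$, because $2^k>(1+j)/4$ and $D\leq d(G)$. For $j=0$, the
density is at most $1/V(1)$.
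\end{proof}

\begin{appendix}

\section{Technical remarks for Section~\ref{S2}}
\label{AA}

\begin{remark}\normalfont\label{RA}
Assume that there is no ancillary statistic, that $\phi_0$ is regular of
order $\gamma$, and that $E|e|^{1+\gamma}<\infty$. We show that
$M(t)=O(t^\gamma)$. The set $F=\{|r|\leq1\}$ is compact, so that $|e|\leq L$
on $F$ for some $L$. As $t\downarrow0$, the compact sets
$\{|r|\leq t\}=\{|\psi|\leq t^\gamma\}$ decrease to the zero set of $\psi$,
near which $\psi$ is a submersion. Their probability is thus $O(t^\gamma)$.
Outside $F$, the inequality $|r|\leq t|e|$ implies that $t|e|>1$. Therefore
$$
M(t)\quad\leq\quad L\,P(|r|\leq Lt)\;+\;t^\gamma E|e|^{1+\gamma}
\quad=\quad O(t^\gamma).
$$
\end{remark}

\section{Proof of Lemma~\ref{exchange}}
\label{AB}

Write $\mathfrak g$ for the Lie algebra of $G$. For $b\in S_a$, define a
linear form on $\mathfrak g$ by
$$
\omega_b(X)\quad=\quad\frac{d}{dt}\,\psi_a(b\exp(tX))\Big|_{t=0}.
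$$
By regularity, $S_a$ is a non-empty compact $C^1$-hypersurface, and each
$\omega_b$ is non-zero. Note that $d(G)>1+\gamma$ entails $d(G)\geq2$.

\begin{lemma}\label{normals}
If $\phi_0$ is regular of order $\gamma$ and $d(G)\geq2$, then for each $a$
there are points $\bar b,\hat b\in S_a$ such that $\omega_{\bar b}$ and
$\omega_{\hat b}$ are linearly independent.
\end{lemma}

\begin{proof}
Otherwise, all the forms $\omega_b$ have the same kernel $\mathfrak h$, which
has codimension one. For $X\in\mathfrak h$, the left-invariant vector field
generated by $X$ is tangent to $S_a$. By Peano's theorem it has an integral
curve within $S_a$ through each $b\in S_a$, and by uniqueness in $G$ this
curve is $t\mapsto b\exp(tX)$. Since $S_a$ is compact, $b\exp(tX)\in S_a$ for
all $t$. The group generated by $\exp(\mathfrak h)$ is therefore contained in
$b^{-1}S_a$. Its closure $H$ is a compact subgroup whose Lie algebra contains
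$\mathfrak h$. Hence $G/H$ is a connected manifold of dimension at most one,
and it carries a $G$-invariant Riemannian metric. The image of $\lambda$ on
$G/H$ is invariant, and so it is a multiple of Riemannian volume. The image
of $U^k$ lies in a ball of radius $O(k)$. This gives $V(k)=O(k)$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{exchange}]
Fix a countable base of $G$ that consists of relatively compact open sets.
Fix $a$ for the moment, take $\bar b$ and $\hat b$ from Lemma~\ref{normals},
and let $O$ be the union of two base sets that contain $\bar b$ and $\hat b$,
respectively. Choose these sets so small that $\psi_a$ is a $C^1$-submersion
on a neighborhood of the closure of $O$. Then, for all sufficiently large
integers $L$, we have
\begin{equation}\label{B1}
\kappa(a)\geq1/L
\qquad\text{and}\qquad
\nuc\big(O\cap\{|\psi_a|<s\}\big)\;\leq\;Ls
\end{equation}
for each $s\in(0,1/L]$.

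Consider the map $\Xi(b,b')=(\psi_a(b),\psi_a(b'),bb'^{-1})$ from $O\times O$
to $\R^2\times G$. We differentiate it along the curves
$(\bar b\exp(tX),\hat b\exp(tY))$. Up to a linear isomorphism in the last
component, its differential at $(\bar b,\hat b)$ is
$$
(X,Y)\quad\mapsto\quad
\big(\omega_{\bar b}(X),\;\omega_{\hat b}(Y),\;X-Y\big).
$$
This map is onto, because the two forms are linearly independent. The same is
true at $(\hat b,\bar b)$. Near these two points, $\Xi$ is thus a coordinate
projection in suitable $C^1$-coordinates. Since $\nuc$ has a continuous
positive density in each chart, there is a base set
$N\ni\bar b\hat b^{-1}$ such that, for all sufficiently large $L$, the image
of $\nuc\otimes\nuc$ under $\Xi$ is at least $L^{-1}$ times the product of
Lebesgue measure and $\lambda$ on $(-1/L,1/L)^2\times(N\cup N^{-1})$. Write
$$
\Omega_s(a)\quad=\quad
\{(b,b')\in O\times O:\;-s<\psi_a(b)<0<\psi_a(b')<s\}.
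$$
We obtain
\begin{equation}\label{B2}
(\nuc\otimes\nuc)\big\{(b,b')\in\Omega_s(a):\;bb'^{-1}\in B\big\}
\quad\geq\quad s^2\lambda(B)/L
\end{equation}
for each Borel set $B\subseteq N\cup N^{-1}$ and each $s\in(0,1/L]$.

There are only countably many triples $(O,N,L)$. So one of them satisfies
\eqref{B1} and \eqref{B2}, for each $s\in(0,1/L]$, for all $a$ in a set
$\A_0$ of outer $m$-measure $\eta>0$. Fix this triple, and set $s_0=1/L$. For
$s\leq s_0$, let $\A_s\supseteq\A_0$ be the measurable set of those $a$ for
which \eqref{B1} holds at this $s$. Define $\mu_s$ as the restriction of
$s^{-2}\,m\otimes\nuc\otimes\nuc$ to the set where $a\in\A_s$ and
$(b,b')\in\Omega_s(a)$. By \eqref{B1}, properties (a) and (b) hold for each
$K\geq L^2$.

The left-hand side of \eqref{B2} is measurable in $a$. Integrating it over
$\A_s$, we see that the image of $\mu_s$ under $bb'^{-1}$ is at least
$(\eta/L)\lambda$ on $N\cup N^{-1}$. The image in (c) is hence at least
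$(\eta/L)^2$ times the convolution of $\lambda|_N$ and $\lambda|_{N^{-1}}$.
This convolution has the $\lambda$-density $g\mapsto\lambda(N\cap gN)$, which
is continuous and is positive at the identity. Property (c) follows upon
taking $U$ small and $K$ large.
\end{proof}

\section{Proof of Lemma~\ref{pure}}
\label{AC}

The following extreme-point argument is of Lyapunov type; a similar one is
used by \cite{Kor13}.

\begin{proof}[Proof of Lemma~\ref{pure}]
Write $u=(x,a)$, and let $q(u,\theta)$ be a jointly measurable density of the
data with respect to $\rho\otimes m$. Let $\mathcal C$ be the set of all
procedures that vanish outside $T$ and whose volume and coverage probability
agree with those of $\phi$ almost everywhere. We regard $\mathcal C$ as a
subset of $L^\infty(\rho\otimes m\otimes\nu)$. The sections of $T$ have
finite measure, and $q(\cdot,\theta)$ integrates to one. The constraints can
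therefore be expressed through integrals against integrable functions, so
that $\mathcal C$ is convex and weak-$*$ compact. By the Krein--Milman
theorem it has an extreme point $\tilde\phi$. We claim that $\tilde\phi$
takes only the values $0$ and $1$, almost everywhere.

Otherwise, $F=\{\epsilon<\tilde\phi<1-\epsilon\}$ has positive measure for
some $\epsilon>0$. The spaces $(G\times\A,\rho\otimes m)$ and $(G,\nu)$ are
standard, $\sigma$-finite and non-atomic. Up to null sets, we may thus
identify each of them with an interval that carries Lebesgue measure. By
Lebesgue's density theorem, $F$ fills more than $8/9$ of some square with
sides parallel to the axes. Divide this square into $3\times3$ congruent
squares. Then the first of these contains a set of positive measure of points
whose nine translates $(u_i,\theta_j)$, $1\leq i,j\leq3$, all lie in $F$. For
each such point, the six linear equations
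$$
\sum_{j=1}^3\xi_{ij}=0\quad(i=1,2,3),
\qquad\qquad
\sum_{i=1}^3\xi_{ij}\,q(u_i,\theta_j)=0\quad(j=1,2,3)
$$
in nine unknowns have a solution with $\max_{i,j}|\xi_{ij}|=1$. Gaussian
elimination gives a measurable choice. Set $\xi(u_i,\theta_j)=\xi_{ij}$, and
set $\xi=0$ elsewhere. The first three equations show that adding a multiple
of $\xi$ preserves the volume, and the last three show that it preserves the
coverage probability. Hence $\tilde\phi+\epsilon\xi$ and
$\tilde\phi-\epsilon\xi$ are distinct elements of $\mathcal C$, which
contradicts the choice of $\tilde\phi$.
\end{proof}

\end{appendix}

\end{document}
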